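# Spectral multiplicities for mixing flows and Abelian group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a non-compact locally compact second countable Abelian group and let $E$ be a non-empty subset of $\mathbb N\cup\{\infty\}$. It is shown that $E$ is the set of spectral multiplicities of a free mixing probability preserving action $T$ of $G$. Moreover, $E$ is the set of spectral multiplicities of $T_g$ for every $g$ that lies in no compact subgroup of $G$. In particular, this solves the spectral multiplicity problem for transformations and for flows.

## 0. Introduction

Let $G$ be a non-compact locally compact second countable (l.c.s.c.) Abelian group. A measure preserving action $T=(T_g)_{g\in G}$ on a standard probability space $(X,\mu)$ determines the Koopman representation
$$U_T(g)f:=f\circ T_g^{-1},\qquad f\in L^2_0(X,\mu):=L^2(X,\mu)\ominus\mathbb C .$$
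We write $\mathcal M(T)\subset\mathbb N\cup\{\infty\}$ for the set of essential values of its spectral multiplicity function. The *spectral multiplicity problem* is the following question:

> *which sets are of the form $\mathcal M(T)$ for an ergodic (weakly mixing, mixing) free action $T$?*

For $G=\mathbb Z$, weakly mixing realizations are known for the sets containing $1$ [KwL], the sets containing $2$ [KaL], [Da2], the singletons [Ag], the sets $n\cdot F$ with $1\in F$ [Da1], the sets $\{p,q,pq\}$ [Ry2], and several other special families listed in the survey [Da4]. The set $\{3,4\}$ belongs to none of them. Mixing realizations are known, in particular, for the sets meeting $\{1,2\}$ [Da3] and for the singletons [Ti2]. It is conjectured in [Da4] that every realizable set has a mixing realization.

For $G=\mathbb R$, Danilenko and Lemańczyk [DaL] realized every $E\subset\mathbb N$ with $E\cap\{1,2\}\neq\emptyset$ by a weakly mixing flow such that $\mathcal M(T_t)=E$ for all $t\ne0$. They also obtained partial results for other groups. Singletons, sets such as $\{p,q,pq\}$, and semigroups were realized by weakly mixing actions of $\mathbb R^d$ and of countable groups in [DaS] and [So]. Mixing flows with $\mathcal M(T)=\{2\}$ appear in [RyT].

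We remove the restrictions on $E$ and on $G$, and we obtain mixing. Call $g\in G$ *non-compact* if it belongs to no compact subgroup. Equivalently, $g^k\to\infty$ as $k\to\infty$.

**Theorem 0.1 (Main theorem).** *Let $G$ be a non-compact l.c.s.c. Abelian group and let $\emptyset\ne E\subset\mathbb N\cup\{\infty\}$.*

*(i) There is a free mixing probability preserving action $T$ of $G$ with $\mathcal M(T)=E$.*

*(ii) This action can be chosen so that $\mathcal M(T_g)=E$ for every non-compact $g\in G$.*

Taking $G=\mathbb R$, we see that every non-empty $E$ is realized by a mixing flow and simultaneously by all its time-$t$ maps, $t\neq0$. Hence every $E$ is realized by a mixing transformation, and the conjecture from [Da4] holds. Neither non-compactness assumption can be dropped (Remark 6.1).

We now comment on the proof. Fix a finite $n\in E$. The action $T$ is a compact Abelian extension of an action with homogeneous spectrum of multiplicity $n$. As in [Ag] and [DaS], the multiplicity $n$ of the base comes from an auxiliary group containing a cyclic shift of $n$ coordinates. As in [KwL], the other multiplicities count the points of certain orbits in a group of characters. The point is that the shift does *not* lift to the extension, so these counts are not multiplied by $n$. For $n=2$ this effect was obtained in [KaL], [Da2] and [DaL] by means of Cartesian squares. We obtain it for every $n$ from a generic action of a single auxiliary group. Its symmetries are built from involutions, which lets us treat all $G$ at once.

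To get mixing we use the leash metric of Alpern [Al] and Tikhonov [Ti1], and Ryzhikov's idea of passing to a limit of nearly mixing systems [Ry1]. Our nearly mixing systems are averages of many spectrally disjoint ones whose correlations are large at different times.

Section 1 contains algebraic and spectral preliminaries. Section 2 introduces a space of invariant measures and two ways to approximate its elements. Generic properties of these measures are established in Sections 3 and 4, and are transferred to mixing measures in Section 5. Theorem 0.1 is proved in Section 6.

## 1. Preliminaries

Let $A$ be the direct sum of countably many copies of $\mathbb Z/2\mathbb Z$, written multiplicatively. It acts on the group algebra $\mathbb F_2[A]$ by multiplication. We need the following variant of the algebraic lemma from [KwL] and [Da2].

**Algebraic Lemma 1.1.** *For every non-empty $E\subset\mathbb N\cup\{\infty\}$ there is an additive subgroup $B_0\subset\mathbb F_2[A]$ such that*
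$$E=\{\#(Ab\cap B_0)\mid 0\ne b\in B_0\}.$$

*Proof.* We build an increasing sequence of finite subgroups, starting from $\{0\}$. Each non-zero orbit $O$ that meets the current subgroup $V$ carries a label $e(O)\in E$ with $\#(O\cap V)\le e(O)$.

Take $0\ne u\in\mathbb F_2[A]$ such that either (a) $Au$ is labelled and $\#(Au\cap V)<e(Au)$, or (b) $Au\cap V=\emptyset$. In case (b) give $Au$ any label. Choose a finite subgroup $A'\subset A$ with $V\cup\{u\}\subset\mathbb F_2[A']$ and an element $a\in A\setminus A'$. Put $V':=V+\{0,au\}$.

Every element of $V\cup\{au\}$ is supported in one coset of $A'$. For $0\ne v\in V$, the support of $v+au$ meets two cosets. Hence the orbit of $v+au$ misses $V\cup\{au\}$.

Suppose that $x(v+au)=v'+au$ with $x\in A$ and $v,v'\in V\setminus\{0\}$. Comparing supports, we get $x\in A'\cup aA'$. If $x\in A'$ then $v'=xv$. If $x=ax'$ with $x'\in A'$ then $v'=x'u$ and $u=x'v$, so $v'=v$. Thus the orbit of $v+au$ meets $V'$ in at most $\#(Av\cap V)$ points, and we label it $e(Av)$. The orbit $Au$ gains one point, and the other old orbits gain none.

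Step (b) is always available because there are infinitely many orbits. Arrange the steps so that every element of $E$ is used as a label and every labelled orbit is inspected infinitely often, step (a) being applied to it whenever possible. The union $B_0$ of the subgroups satisfies $\#(O\cap B_0)=e(O)$ for all labelled $O$. ∎

Let $U$ be a unitary representation of an l.c.s.c. Abelian group $S$ in a separable Hilbert space $\mathcal H$. Extend $U$ linearly to the algebra $\mathbb C[S]$ of finite linear combinations. Denote by $W^*(U)$ the von Neumann algebra generated by $U$. Two representations are *disjoint* if their maximal spectral types are mutually singular. We use three standard consequences of the spectral theorem.

- **(S1)** If $U_1,\dots,U_M$ are pairwise disjoint, then $W^*(\bigoplus U_i)=\bigoplus W^*(U_i)$, and the set of multiplicities of $\bigoplus U_i$ is the union of those of the $U_i$.
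- **(S2)** The set of multiplicities of $U$ depends only on $W^*(U)$.
- **(S3)** If $U(s_k)\to I$ and $U'(s_k)\to0$ weakly, then $U$ and $U'$ are disjoint.

For $f,f_1,\dots,f_r\in\mathcal H$, a vector $f'$ in the space of a representation $U'$, and $g,z\in S$, put
$$\alpha^S_m(f_1,\dots,f_r):=\inf_{h_l\in\mathcal H,\ p_{il}\in\mathbb C[S]}\ \max_i\Big\|f_i-\sum_{l=1}^mU(p_{il})h_l\Big\|,$$
$$\beta^S(f,f'):=\inf_{p\in\mathbb C[S]}\big(\|U(p)f-f\|+\|U'(p)f'\|\big),$$
$$\gamma_{g,z}(f_1,\dots,f_r):=\inf_{p\in\mathbb C[\langle g\rangle]}\ \max_i\|U(p)f_i-U(z)f_i\|.$$
These numbers do not change if $\mathcal H$ is replaced by an invariant subspace containing the given vectors. For $\alpha$, this is seen by projecting the $h_l$.

**Lemma 1.2.** *Let $\mathcal T$ and $\mathcal T'$ be total subsets of the spaces of $U$ and $U'$.*

*(i) The multiplicity of $U$ is at most $m$ if and only if $\alpha_m^S$ vanishes on all finite subsets of $\mathcal T$.*

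*(ii) $U$ and $U'$ are disjoint if and only if $\beta^S$ vanishes on $\mathcal T\times\mathcal T'$.*

*(iii) $U(z)\in W^*(U(g))$ if and only if $\gamma_{g,z}$ vanishes on all finite subsets of $\mathcal T$.*

*Proof.* (i) This is a form of Chacon's lemma [Ch]. Necessity is clear. If $\alpha^S_m$ vanishes on the finite subsets of $\mathcal T$, then it vanishes on all finite subsets of $\mathcal H$. Suppose the multiplicity exceeds $m$ on a set of positive measure. Then there are unit vectors $v_0,\dots,v_m$ with a common spectral measure and pairwise orthogonal cyclic subspaces. Let $P$ be the projection onto an invariant subspace generated by $m$ vectors. In the direct integral decomposition, the fibers of $P$ have rank at most $m$. Hence $\sum_i\|Pv_i\|^2\le m$, and $\alpha^S_m(v_0,\dots,v_m)\ge(m+1)^{-1/2}$. This is a contradiction.

(ii) Trigonometric polynomials are dense in $L^2(\sigma_f+\sigma_{f'})$, where $\sigma_f,\sigma_{f'}$ are the spectral measures. So $\beta^S(f,f')=0$ exactly when $\sigma_f\perp\sigma_{f'}$.

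(iii) Necessity follows from the bicommutant theorem. Conversely, let $X$ commute with $U(g)$. The operator $D:=U(p)-U(z)$ is normal, so for $f_1,f_2\in\mathcal T$,
$$|\langle (XU(z)-U(z)X)f_1,f_2\rangle|\le\|X\|\,(\|Df_1\|\|f_2\|+\|f_1\|\|Df_2\|).$$
The right side can be made arbitrarily small. Hence $X$ commutes with $U(z)$. ∎

## 2. Mosaic measures and periodic measures

In Sections 2 and 3, $\Gamma=G\times\Delta$, where $\Delta$ is any l.c.s.c. group that is the union of compact open subgroups $D_1\subset D_2\subset\cdots$. The group $\Gamma$ is unimodular. We write it multiplicatively and denote Haar measure by $|\cdot|$.

A *window* is a compact subset of $\Gamma$ containing the identity $e$. For a window $W$ and a compact set $\Phi$ of positive measure, put
$$\Phi^-_W:=\{x\mid Wx\subset\Phi\},\qquad \rho(\Phi,W):=|\Phi_W^-|/|W^{-1}\Phi|.$$

Write $G$ as an increasing union of compactly generated open subgroups $G_j$, and put $\Gamma_j:=G_j\times D_j$. By [HR, Theorem 9.8], $G_j$ is isomorphic to $\mathbb R^{k'}\times\mathbb Z^{k''}\times C$ with $C$ compact. Let $\Lambda_j\subset G_j$ be the lattice $N_j\mathbb Z^{k'}\times N_j\mathbb Z^{k''}$, and let
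$$\Phi_j:=[0,N_j]^{k'}\times\{0,\dots,N_j-1\}^{k''}\times C\times D_j.$$
Up to a null set, $\Phi_j$ is a fundamental domain for $\Lambda_j$ in $\Gamma_j$. We take the integers $N_j$ so large that
$$\rho(\Phi_j,W)\to1\quad\text{for every window }W.\tag{2-1}$$
Since $\Gamma$ is not compact, this implies $|\Phi_j|\to\infty$.

Let $\Omega=\Omega(\Gamma):=\{\omega\in L^\infty(\Gamma)\mid0\le\omega\le1\}$ with the weak$^*$ topology. It is compact and metrizable, and its elements are called *names*. The group $\Gamma$ acts on $\Omega$ continuously by $(x\omega)(y):=\omega(yx)$.

A function $f\in C(\Omega)$ is *local, with window $W$*, if $f(\omega)$ depends only on $\omega\restriction W$. By the Stone–Weierstrass theorem, we can fix real local functions $\varphi_1,\varphi_2,\dots$ with $|\varphi_i|\le1$ whose linear span is dense in $C(\Omega)$.

Let $\mathcal P=\mathcal P(\Gamma)$ be the compact convex set of $\Gamma$-invariant probability measures on $\Omega$, with the metric
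$$d(\nu,\nu'):=\sum_i2^{-i}|\nu(\varphi_i)-\nu'(\varphi_i)|.$$
Topological terms and the word *generic* refer to $d$ unless stated otherwise. Let $U_\nu$ be the Koopman representation of $\Gamma$ in $L^2(\nu)$. Put
$$c_\nu(f,f';x):=\int f(x\omega)f'(\omega)\,d\nu-\nu(f)\nu(f'),\qquad c_\nu(x):=\big(2^{-i-l}c_\nu(\varphi_i,\varphi_l;x)\big)_{i,l}\in\ell^1 .$$
Then $\|c_\nu(x)\|\le1$, and $c_\nu(x)$ is jointly continuous in $(\nu,x)$. The set of measures that are mixing for $\Gamma$ is
$$\mathrm{Mix}:=\{\nu\in\mathcal P\mid c_\nu(x)\to0\text{ as }x\to\infty\}.$$
The *leash metric* on $\mathcal P$ is
$$d^*(\nu,\nu'):=d(\nu,\nu')+\sup_{x\in\Gamma}\|c_\nu(x)-c_{\nu'}(x)\|.$$
The space $(\mathrm{Mix},d^*)$ is complete, because a $d^*$-Cauchy sequence converges in $\mathcal P$ and its functions $c_\nu(\cdot)$ converge uniformly.

Our first construction is a version of Matheron's dead leaves model [Ma]. Let $\Phi\subset\Gamma$ be compact with $|\Phi|>0$. Let $\eta$ be any probability measure on $\Omega$, not necessarily invariant. Take a Poisson process on $\Gamma\times(0,\infty)\times\Omega$ with intensity $\text{Haar}\times\text{Lebesgue}\times\eta$. Regard a point $(x,t,\omega)$ as a *leaf* that falls at time $t$, occupies the set $\Phi x^{-1}$, and is painted with $x\omega$.

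Give each $y\in\Gamma$ the value painted at $y$ on the first leaf that covers $y$. Almost surely this defines a name $\zeta\in\Omega$. Its distribution is called the *mosaic measure* $[\Phi,\eta]$.

**Lemma 2.1.** *(i) $[\Phi,\eta]\in\mathrm{Mix}$.*

*(ii) Let $f$ have window $W$ and $|f|\le1$. If $\Sigma\subset\Phi_W^-$ is a Borel set of positive measure, then*
$$\Big|[\Phi,\eta](f)-\frac1{|\Sigma|}\int_\Sigma\int f(x\omega)\,d\eta(\omega)\,dx\Big|\le2\Big(1-\frac{|\Sigma|}{|W^{-1}\Phi|}\Big).$$

*Proof.* Translating $\zeta$ by $x'$ amounts to replacing each leaf $(x,t,\omega)$ with $(x'x,t,\omega)$. So $[\Phi,\eta]$ is invariant. The restriction $\zeta\restriction W$ depends only on the leaves with $x\in W^{-1}\Phi$. Hence $\zeta\restriction W$ and $\zeta\restriction Wx'$ are independent for all $x'$ outside a compact set. This gives (i).

For the first leaf that meets $W$, the position $x$ is uniform in $W^{-1}\Phi$, and $\omega$ is independent of $x$ with law $\eta$. If $x\in\Sigma$ then $f(\zeta)=f(x\omega)$. This gives (ii). ∎

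**Lemma 2.2.** *Let $\nu\in\mathcal P$ and $\nu^{(j)}:=[\Phi_j,\nu]$. Then $\nu^{(j)}\to\nu$, so $\mathrm{Mix}$ is dense in $\mathcal P$. Moreover, for each $\nu_0\in\mathrm{Mix}$,*
$$\limsup_j d^*(\nu^{(j)},\nu_0)\le d^*(\nu,\nu_0).$$

*Proof.* Let $f,f'$ be two of the $\varphi_i$, with a common window $W$. Put $\rho_j:=\rho(\Phi_j,W)$. Lemma 2.1(ii) gives $|\nu^{(j)}(f)-\nu(f)|\le2(1-\rho_j)$. Hence $\nu^{(j)}\to\nu$.

Fix $x\in\Gamma$. With probability at least $1-2(1-\rho_j)$, the first leaf meeting $W$ covers $W$ and the first leaf meeting $Wx$ covers $Wx$. The probability that this happens and the two leaves coincide is $\kappa_j(x):=\rho(\Phi_j,W\cup Wx)$.

Condition on the positions and times of all leaves. On the above event, the conditional expectation of $f(x\zeta)f'(\zeta)$ is $\int f(x\omega)f'(\omega)\,d\nu$ if the two leaves coincide, and $\nu(f)\nu(f')$ otherwise. Therefore
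$$|c_{\nu^{(j)}}(f,f';x)-\kappa_j(x)c_\nu(f,f';x)|\le8(1-\rho_j).$$
Omitting the arguments $(f,f';x)$, we obtain
$$|c_{\nu^{(j)}}-c_{\nu_0}|\le|c_\nu-c_{\nu_0}|+(1-\kappa_j(x))|c_{\nu_0}|+8(1-\rho_j).$$
By (2-1), $\kappa_j\to1$ uniformly on compact sets. Since $\nu_0$ is mixing, the last two terms tend to $0$ uniformly in $x$. Summing with the weights $2^{-i-l}$ completes the proof. ∎

**Lemma 2.3.** *The measures of full support form a dense $G_\delta$ in $\mathcal P$.*

*Proof.* Let $O\subset\Omega$ be a non-empty open set defined by conditions on a window $W$. Such sets form a base, and the condition $\nu(O)>0$ is open. Take $\omega\in O$ and a compact neighborhood $\Phi$ of $W$. With positive probability, the first leaf meeting $W$ has its position $x$ as close to $e$ as we like. Hence $[\Phi,\delta_\omega](O)>0$. Adding a small multiple of this measure to any $\nu$ and normalizing shows that the condition is dense. ∎

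We turn to the second construction. Let $\eta$ be a $\Gamma_j$-invariant probability measure on $\Omega(\Gamma_j)$. Placing independent $\eta$-distributed names on the cosets $\Gamma_jx$ gives a measure in $\mathcal P$, called the *extension* of $\eta$. It depends continuously on $\eta$.

Consider the compact group $Y_j:=\Gamma_j/\Lambda_j=(G_j/\Lambda_j)\times D_j$. A Borel function $h:Y_j\to[0,1]$ defines a $\Gamma_j$-equivariant map
$$Y_j\ni y\mapsto\omega_y\in\Omega(\Gamma_j),\qquad\omega_y(x):=h(xy).$$
The extension of the image of Haar measure under this map is called a *periodic measure of level $j$*.

**Lemma 2.4.** *Every non-empty open subset of $\mathcal P$ contains periodic measures of all sufficiently large levels.*

*Proof.* The subset contains a mixing measure $\nu$. Since $|\Phi_j|\to\infty$, the averages $|\Phi_j|^{-1}\int_{\Phi_j}\varphi_i(x\omega)\,dx$ converge to $\nu(\varphi_i)$ in $L^2(\nu)$. So, given $r$, for each large $j$ there is $\omega$ for which these averages are close to $\nu(\varphi_i)$ for all $i\le r$.

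Define $h$ by $h=\omega$ on the fundamental domain $\Phi_j$. Let $W$ be a common window of $\varphi_1,\dots,\varphi_r$. Then $\varphi_i(\omega_{x\Lambda_j})=\varphi_i(x\omega)$ for $x\in(\Phi_j)^-_W$. It remains to apply (2-1). ∎

## 3. Weak limits and cyclic subgroups

We first show that, generically, a central involution is a function of the $G$-action.

**Proposition 3.1.** *There is $\lambda\in[0,1/3]$ with the following property. Let $\tau$ be a central element of $\Delta$ with $\tau^2=e$. Then for a generic $\nu\in\mathcal P$ there is a sequence $g_k\to\infty$ in $G$ such that*
$$U_\nu(g_k)\to V_\nu:=\lambda I+(1-\lambda)U_\nu(\tau)\quad\text{weakly}.$$
*In particular, $U_\nu(\tau)\in W^*(U_\nu\restriction G)$. Taking $\tau=e$, a generic $\nu$ is rigid for $G$.*

*Proof.* We claim that there are $m\in\{2,3,\dots,\infty\}$ and $s_k\in G$ such that $s_k^i\to\infty$ for $0<i<m$, and $s_k^m\to e$ if $m<\infty$. Take $t_k\to\infty$. Passing to a subsequence, we may assume that for each $i\geq1$ the sequence $t_k^i$ converges or tends to infinity. If it never converges, put $m=\infty$ and $s_k=t_k$. Otherwise let $m$ be the least $i$ for which it converges, and put $s_k=t_{k'}t_k^{-1}$ with $k'$ sufficiently large in terms of $k$. This proves the claim. Set $\lambda:=1/m$ if $m$ is odd, and $\lambda:=0$ if $m$ is even or infinite.

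Fix $r$, $\epsilon>0$ and a compact set $C\subset G$. Consider the open set of those $\nu$ for which some $g\in G\setminus C$ satisfies
$$|\langle (U_\nu(g)-V_\nu)f,f'\rangle|<\epsilon\quad\text{for all }f,f'\in\{\varphi_1,\dots,\varphi_r\}.\tag{3-1}$$
It suffices to show that this set is dense.

Fix $\nu\in\mathcal P$. Let $W$ be a common window of $\varphi_1,\dots,\varphi_r$, let $O$ be a compact neighborhood of $e$ in $G$, and put $W':=WO\cup W\tau$. Let $\Phi:=\Phi_j$ with $j$ large. Let $q:=m$ if $m<\infty$, and let $q$ be a large integer otherwise. Finally, let $s:=s_k$ with $k$ so large that $s^{-1}\notin C$, the sets $\Phi s^i$ for $0\le i<q$ are pairwise disjoint, and $s^m\in O$ if $m<\infty$.

Put $\Psi:=\bigcup_{0\le i<q}\Phi s^i$. For $\omega\in\Omega$ define a name $\omega'$, vanishing off $\Psi$, by
$$\omega'(ys^i):=\omega(y\tau^i),\qquad y\in\Phi,\ 0\le i<q.$$
Let $\eta$ be the image of $\nu$ under $\omega\mapsto\omega'$, and let $\nu':=[\Psi,\eta]$.

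For $x\in\Phi^-_{W'}$ and $0\le i<q$, the names $xs^i\omega'$ and $\tau^ix\omega$ agree on $W'$. Apply Lemma 2.1(ii) with $\Sigma=\bigcup_{0\le i<q}\Phi^-_{W'}s^i$. For every $F$ with window $W'$ and $|F|\le1$, we get
$$|\nu'(F)-\nu(F)|\le2(1-\rho(\Phi,W')).\tag{3-2}$$

Now let $F(\omega):=f(s\omega)f'(\omega)$. Its window is $W'':=W\cup Ws$. For $x\in\Phi^-_{W'}$ and $0\le i<q-1$, we have $xs^i\in\Psi^-_{W''}$ and
$$\int F(xs^i\omega')\,d\nu(\omega)=\int f(\tau\omega)f'(\omega)\,d\nu(\omega).$$

If $m=\infty$, apply Lemma 2.1(ii) with $\Sigma=\bigcup_{0\le i<q-1}\Phi^-_{W'}s^i$, noting that $|W''^{-1}\Psi|\le(q+1)|W'^{-1}\Phi|$.

If $m<\infty$, then $s^m\in O$ implies that $xs^{m-1}\in\Psi^-_{W''}$ as well, and that $|W''^{-1}\Psi|\le m|W'^{-1}\Phi|$. Moreover,
$$\int F(xs^{m-1}\omega')\,d\nu(\omega)=\int f(s^m\tau^{m-1}\omega)f'(\omega)\,d\nu(\omega),$$
which tends to $\int f(\tau^{m-1}\omega)f'(\omega)\,d\nu$ as $k\to\infty$. Here we apply Lemma 2.1(ii) with $\Sigma=\bigcup_{0\le i<m}\Phi^-_{W'}s^i$.

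In both cases $\langle U_{\nu'}(s^{-1})f,f'\rangle=\nu'(F)$ is as close as we like to $\langle V_\nu f,f'\rangle$. By (3-2), the latter is close to $\langle V_{\nu'}f,f'\rangle$. So $\nu'$ satisfies (3-1) with $g=s^{-1}$. Since $r$ may be increased, (3-2) also shows that $\nu'$ can be taken arbitrarily close to $\nu$. ∎

Let $H_\nu$ be the orthocomplement in $L^2(\nu)$ of the $G$-invariant vectors. Fix a countable dense subgroup $G_0\subset G$. The countable set of local functions
$$\mathcal T:=\{\varphi_i\circ g-\varphi_i\mid i\ge1,\ g\in G_0\}$$
is total in $H_\nu$ for every $\nu$.

The non-compact elements of $G_j$ form the complement of its largest compact subgroup. Hence the set of all non-compact elements of $G$ is a countable union of compact sets, which we denote generically by $J$.

Let $\mathcal I$ be the set of $\nu\in\mathcal P$ such that, on $H_\nu$, we have $U_\nu(G)\subset W^*(U_\nu(g))$ for every non-compact $g\in G$.

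**Proposition 3.2.** *$\mathcal I$ is a dense $G_\delta$ in $\mathcal P$.*

*Proof.* By Lemma 1.2(iii), $\mathcal I$ is a countable intersection of sets of the form
$$\{\nu\mid\gamma_{g,z}(f_1,\dots,f_r)<\epsilon\text{ in }L^2(\nu)\text{ for all }g\in J\},\tag{3-3}$$
with $z\in G_0$ and $f_1,\dots,f_r\in\mathcal T$. The quantity $\gamma_{g,z}$ is an infimum of continuous functions of $(\nu,g)$, and $J$ is compact. So (3-3) is open. We show that it meets any given $d$-ball $O$.

Choose $j$ such that $\Gamma_j$ contains $J$, $z$ and windows of $f_1,\dots,f_r$, and such that $O$ contains a periodic measure of level $j$.

Let $Z$ be a compact metrizable Abelian group, written additively. Let $\psi:G_j\to Z$ be a continuous homomorphism and $h:Z\times D_j\to[0,1]$ a Borel function. Denote by $\nu(Z,\psi,h)$ the extension of the law of the random name
$$(g,\delta)\mapsto h(\psi(g)+y,\delta\delta'),\qquad (y,\delta')\text{ Haar distributed in }Z\times D_j .$$
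Our periodic measure has this form. The measure $\nu(Z,\psi,h)$ depends continuously on $h\in L^1$, and on $\psi$ in the topology of uniform convergence on compact sets. Indeed, a small change of either changes the random name little in expected $L^1$-norm on each window.

Replace $h$ by its conditional expectation on a sufficiently large quotient of $Z$ with finitely generated dual. We may then assume that $Z$ is a closed subgroup of a torus $\mathbb T^s=\mathbb R^s/\mathbb Z^s$. Next, compose $h$ with a Borel map $\mathbb T^s\to Z$ that commutes with translations by $Z$. This does not change the measure. Thus $O$ contains a measure $\nu(\mathbb T^s,\psi,h)$.

Let $\ell:G_j\to\mathbb R^k$ be a continuous homomorphism whose kernel is the largest compact subgroup of $G_j$. Given $M$, choose real $s\times k$ matrices $\Theta_1,\dots,\Theta_M$ whose entries are jointly algebraically independent over $\mathbb Q$. Put $\psi_i:=\psi+\Theta_i\ell \bmod\mathbb Z^s$. We take the entries so small that all $\nu_i:=\nu(\mathbb T^s,\psi_i,h)$ lie in $O$. Then $\bar\nu:=M^{-1}\sum\nu_i$ lies in $O$ too.

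In $L^2(\nu_i)$, the $G_j$-spectral measures of $f_1,\dots,f_r$ are carried by the characters
$$\chi_{i,v}:=\exp\big(2\pi\sqrt{-1}\,\langle v,\psi_i(\cdot)\rangle\big),\qquad v\in\mathbb Z^s.$$

Fix $g\in J$. Put $t:=\ell(g)\ne0$, and let $y\in\mathbb R^s$ represent $\psi(g)$. Call a set $\{i,i'\}$ of one or two indices a *collision* if two distinct characters $\chi_{i,v}$ and $\chi_{i',v'}$ agree at $g$. In that case
$$\langle v-v',y\rangle+\langle w,t\rangle=N\in\mathbb Z,\qquad w:=\Theta_i^{\mathsf T}v-\Theta_{i'}^{\mathsf T}v'.$$
Each coordinate of $w$ is a non-zero rational linear form in the entries of the corresponding columns of $\Theta_i$ and $\Theta_{i'}$.

Suppose there are $k+s+1$ pairwise disjoint collisions. The coordinates of their vectors $w$ are jointly algebraically independent. Their vectors $(v-v',N)\in\mathbb Z^{s+1}$ satisfy $k$ linearly independent rational relations. The corresponding combinations of the vectors $w$ are $k$ vectors orthogonal to $t$. Their coordinates are algebraically independent, so they form a basis of $\mathbb R^k$. This contradicts $t\ne0$.

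Hence, after discarding at most $2(k+s)$ indices, no collision remains. So there is a Borel function $u$ on the circle with $|u|\le1$ and $u(\chi_{i,v}(g))=\chi_{i,v}(z)$ for all $v$ and all remaining $i$. For $f\in\{f_1,\dots,f_r\}$, this gives
$$\|u(U_{\bar\nu}(g))f-U_{\bar\nu}(z)f\|^2\le8(k+s)M^{-1}\|f\|_\infty^2 .$$
The operator $u(U_{\bar\nu}(g))$ is a strong limit of polynomials in $U_{\bar\nu}(g)^{\pm1}$. The bound does not depend on $g$. So $\bar\nu$ belongs to (3-3) when $M$ is large. ∎

Let $\mathcal D\subset\mathcal P\times\mathcal P$ be the set of pairs $(\nu,\nu')$ such that the representations of $G$ in $H_\nu$ and $H_{\nu'}$ are disjoint, and so are the representations of $\langle g\rangle$ for every non-compact $g\in G$. This relation is symmetric.

**Lemma 3.3.** *$\mathcal D$ is a $G_\delta$. If $\nu'\in\mathrm{Mix}$, then $\{\nu\mid(\nu,\nu')\in\mathcal D\}$ is dense in $\mathcal P$.*

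*Proof.* By Lemma 1.2(ii), $\mathcal D$ is defined by countably many conditions of two kinds, with $f,f'\in\mathcal T$:
$$\beta^G(f,f')<\epsilon,\qquad\qquad\beta^{\langle g\rangle}(f,f')<\epsilon\ \text{ for all }g\in J.$$
They are open for the same reason as (3-3).

Let $\nu'$ be mixing. By (S3), the first condition holds for all rigid $\nu$, and these are dense by Proposition 3.1. The second holds for all periodic $\nu$ of large level. Indeed, the spectral measure of $f$ for $U_\nu(g)$ is then atomic, while $U_{\nu'}(g)$ has continuous spectrum in $H_{\nu'}$. These $\nu$ are dense by Lemma 2.4. Now apply the Baire theorem. ∎

## 4. Generic actions of the auxiliary group

Suppose that $E\ne\{\infty\}$. Fix a finite $n\in E$, and let $B_0$ be given by Algebraic Lemma 1.1. Put
$$Q:=A^n\rtimes(\mathbb Z/n\mathbb Z),$$
where $\mathbb Z/n\mathbb Z$ shifts the coordinates cyclically. We identify $A$ with the diagonal of $A^n$, which is central in $Q$. Then $B_0\subset\mathbb F_2[A]\subset B:=\mathbb F_2[Q]$.

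Let $K$ be the compact group dual to $B$. We regard elements of $B$ as $\pm1$-valued characters of $K$. The group $Q$ acts on $B$ by left multiplication and on $K$ by duality. From now on,
$$\Delta:=K\rtimes Q,\qquad\text{so that}\quad b(q^{-1}kq)=(qb)(k).$$
Write $A$ as an increasing union of finite subgroups $A_j$. Put $Q_j:=A_j^n\rtimes(\mathbb Z/n\mathbb Z)$ and $D_j:=K\rtimes Q_j$.

If $0\ne b\in B_0$ and $qb\in B_0$, then $q\in A$, by comparison of supports. Hence
$$Qb\cap B_0=Ab\cap B_0,\tag{4-1}$$
and the stabilizer $Q_b$ of $b$ is a finite subgroup of $A$. Choose a set $\mathcal B\subset B_0$ containing exactly one point of each $Q$-orbit that meets $B_0\setminus\{0\}$.

A *type* is either the symbol $0$ or a pair $(b,\theta)$ with $b\in\mathcal B$ and $\theta\in\widehat{Q_b}$. In a unitary representation, the *$0$-subspace* consists of the $K$-invariant vectors. The *$(b,\theta)$-subspace* consists of the vectors on which $K$ acts by $b$ and $Q_b$ acts by $\theta$. Put $m_0:=n$, and $m_\pi:=1$ for every other type $\pi$.

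The projection $P_\pi$ onto the $\pi$-subspace is an average over the compact group $K$ or $K\rtimes Q_b$ against a character. It commutes with $G$ and preserves the class of local functions. So $\mathcal T_\pi:=P_\pi\mathcal T$ is a countable set of local functions that is total in $H_{\nu,\pi}:=P_\pi H_\nu$.

**Definition 4.1.** A measure $\nu\in\mathcal P$ is *good* if

- (a) the multiplicity of $G$ in $H_{\nu,\pi}$ is at most $m_\pi$, for each type $\pi$;
- (b) the representations of $G$ in $H_{\nu,\pi}$ and $H_{\nu,\pi'}$ are disjoint whenever $\pi\ne\pi'$;
- (c) $\nu$ has full support;
- (d) $\nu\in\mathcal I$.

**Theorem 4.2.** *The good measures form a dense $G_\delta$ in $\mathcal P$.*

*Proof.* Conditions (c) and (d) are covered by Lemma 2.3 and Proposition 3.2. By Lemma 1.2, conditions (a) and (b) say that countably many quantities vanish in $L^2(\nu)$:
$$\alpha^G_{m_\pi}(f_1,\dots,f_r),\ \ f_i\in\mathcal T_\pi;\qquad\qquad\beta^G(f,f'),\ \ f\in\mathcal T_\pi,\ f'\in\mathcal T_{\pi'},\ \pi\neq\pi'.$$
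Each of them is upper semicontinuous in $\nu$, since the vectors $h_l$ in the definition of $\alpha$ can be taken in $C(\Omega)$.

Fix one of these quantities and denote it by $\xi^G(\nu)$. When $G$ is replaced by another group $S$, we write $\xi^S$. We must show that $\{\nu\mid\xi^G(\nu)<\epsilon\}$ is dense. By Lemma 2.4, it is enough to approximate a periodic measure $\nu$ of large level $j$, given by a function $h$ on $Y_j$. We may assume that $\Gamma_j$ contains windows of the functions involved and that $Q_j$ contains the stabilizers involved.

*Step 1: right translations.* The map $y\mapsto\omega_y$ pulls our functions back to
$$L^2(Y_j)=L^2(G_j/\Lambda_j)\otimes L^2(D_j),$$
and it preserves their types. The group $G_j$ acts on the first factor with simple spectrum. On the second factor we have the left translations by $D_j$, which define the types. We also have the right translations $R(\delta)u:=u(\,\cdot\,\delta)$, which commute with all of $\Gamma_j$.

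We claim that there is a finite subgroup $N\subset D_j$, in which every element has square $e$, such that
$$\xi^{G_j\times N}=0\quad\text{in }L^2(Y_j),\tag{4-2}$$
where $N$ acts by $R$.

For $b\in B$ and $q\in Q_j$, define $u_{b,q}\in L^2(D_j)$ by $u_{b,q}(kq):=b(k)$ for $k\in K$, and $u_{b,q}:=0$ off $Kq$. The functions $u_{b,q}$, $q\in Q_j$, form a basis of the subspace on which $K$ acts from the left by $b$. We have
$$R(k)u_{b,q}=(q^{-1}b)(k)\,u_{b,q},\qquad k\in K.$$
If $b\in\mathcal B$ and $a\in Q_b\subset Q_j$, then $a$ is central in $Q$ and $a^2=e$. So both the left translation by $a$ and $R(a)$ send $u_{b,q}$ to $u_{b,aq}$. Note also that any finite set of characters of $K$ is separated by a finite subgroup of $K$, because $K$ has exponent $2$. There are four cases.

1. *$\xi=\alpha$ and $\pi=0$.* The $0$-subspace of $L^2(D_j)$ is $\ell^2(Q_j)$. It is generated by $n$ vectors under $R(N)$ for $N:=A_j^n$.

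2. *$\xi=\alpha$ and $\pi=(b,\theta)$.* The $\pi$-subspace of $L^2(D_j)$ has a basis consisting of the vectors $\sum_{a\in Q_b}\theta(a)u_{b,aq}$, one for each coset $Q_bq\subset Q_j$. They are eigenvectors of $R(K)$ with pairwise distinct characters $q^{-1}b$. Let $N\subset K$ separate these characters. Then the subspace is cyclic for $R(N)$.

3. *$\xi=\beta$, and $\pi,\pi'$ have different characters $b,b'$ of $K$* (with $b=0$ for the type $0$). Then $Q_jb\cap Q_jb'=\emptyset$. Let $N\subset K$ separate the characters in $Q_jb\cup Q_jb'$. No character of $N$ occurs in both subspaces.

4. *$\xi=\beta$, $\pi=(b,\theta)$ and $\pi'=(b,\theta')$.* Let $N:=Q_b$. Then $R(N)$ acts on the two subspaces by the distinct characters $\theta$ and $\theta'$.

In each case (4-2) follows.

*Step 2: absorbing $N$ into $G$.* The group $\widetilde\Gamma:=G\times(\Delta\times N)$ is of the kind considered in Sections 2 and 3, and $N$ is central in it. The formula
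$$\widetilde\omega_y(x,\tau):=h(xy\tau),\qquad x\in\Gamma_j,\ \tau\in N,$$
defines a $(\Gamma_j\times N)$-equivariant map $Y_j\to\Omega(\Gamma_j\times N)$. Let $\widetilde\nu\in\mathcal P(\widetilde\Gamma)$ be the extension of the image of Haar measure.

Restriction of names to $\Gamma\times\{e\}$ is a continuous $\Gamma$-equivariant map $p:\Omega(\widetilde\Gamma)\to\Omega(\Gamma)$, and $p_*\widetilde\nu=\nu$. We lift our functions by $p$. The functions in $L^2(\widetilde\nu)$ that depend only on the name on $\Gamma_j\times N$ form a $(G_j\times N)$-invariant subspace. This subspace embeds isometrically and equivariantly in $L^2(Y_j)$. Hence (4-2) gives $\xi^{G\times N}(\widetilde\nu)=0$.

By upper semicontinuity, $\xi^{G\times N}<\epsilon$ in a neighborhood of $\widetilde\nu$. Apply Proposition 3.1 to $\widetilde\Gamma$ and to each $\tau\in N$. We find $\widetilde\nu'$ in this neighborhood, arbitrarily close to $\widetilde\nu$, such that
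$$U_{\widetilde\nu'}(N)\subset W^*(U_{\widetilde\nu'}\restriction G).$$
For this measure, each operator coming from $\mathbb C[G\times N]$ is a strong limit of operators coming from $\mathbb C[G]$. So $\xi^G(\widetilde\nu')=\xi^{G\times N}(\widetilde\nu')<\epsilon$.

Finally, $L^2(p_*\widetilde\nu')$ is a $G$-invariant subspace of $L^2(\widetilde\nu')$ that contains our functions. Therefore $\xi^G(p_*\widetilde\nu')<\epsilon$, and $p_*\widetilde\nu'$ is arbitrarily close to $\nu$. ∎

**Lemma 4.3.** *If $\nu_1,\dots,\nu_M$ are good and $(\nu_i,\nu_{i'})\in\mathcal D$ for $i\ne i'$, then $\bar\nu:=M^{-1}\sum\nu_i$ is good.*

*Proof.* The map $f\mapsto M^{-1/2}(f,\dots,f)$ embeds $L^2(\bar\nu)$ isometrically and $\Gamma$-equivariantly in $\bigoplus_iL^2(\nu_i)$. It sends $H_{\bar\nu}$ into $\bigoplus_iH_{\nu_i}$. By (S1) and the definition of $\mathcal D$, the properties in (a), (b) and (d) hold in this direct sum. They pass to invariant subspaces. Condition (c) is obvious. ∎

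## 5. Passage to mixing actions

Our aim in this section is the following theorem.

**Theorem 5.1.** *The good mixing measures form a dense $G_\delta$ in $(\mathrm{Mix},d^*)$.*

Write the set of good measures as $\bigcap_kO_k$, where $O_1\supset O_2\supset\cdots$ are open and dense in $\mathcal P$. Write $\mathcal D=\bigcap_kO_k'$, where $O_1'\supset O_2'\supset\cdots$ are open in $\mathcal P\times\mathcal P$.

**Lemma 5.2.** *Let $\nu_0\in\mathrm{Mix}$, $0<\epsilon<1$ and $M\ge2$. There is a good measure $\bar\nu$ with $d^*(\bar\nu,\nu_0)\le6\epsilon+2/M$.*

*Proof.* We construct mixing measures $\nu_1^k,\dots,\nu_M^k$ for $k\ge0$, changing one of them at each step. Start with $\nu_i^0:=\nu_0$ and $\epsilon_1:=\epsilon/2$. At step $k\geq1$, let $i(k)\in\{1,\dots,M\}$ be congruent to $k$ modulo $M$.

Choose a compact set $C_k\subset\Gamma$ such that
$$\|c_{\nu_0}(x)\|<\epsilon\quad\text{and}\quad\|c_{\nu_i^{k-1}}(x)\|<\epsilon\qquad\text{for all }i\text{ and all }x\notin C_k.\tag{5-1}$$
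We take the sets $C_k$ increasing, with union $\Gamma$. Put $\nu_i^k:=\nu_i^{k-1}$ for $i\ne i(k)$.

By Lemma 3.3, the conditions
$$\nu\in O_k,\qquad(\nu,\nu_i^k)\in O_k'\ \text{ for all }i\ne i(k)\tag{5-2}$$
define an open dense set of measures $\nu$. By Lemma 2.2 and the joint continuity of $c_\nu(x)$, this set contains a mixing measure $\nu^k_{i(k)}$ with
$$d(\nu^k_{i(k)},\nu^{k-1}_{i(k)})+\sup_{x\in C_k}\|c_{\nu^k_{i(k)}}(x)-c_{\nu^{k-1}_{i(k)}}(x)\|<\epsilon_k.\tag{5-3}$$
Finally, choose $0<\epsilon_{k+1}\le\epsilon_k/2$ so small that (5-2), with $\nu=\nu^k_{i(k)}$, remains true when each $\nu_i^k$ is moved a $d$-distance at most $2\epsilon_{k+1}$.

The limits $\nu_i:=\lim_k\nu_i^k$ exist, and $d(\nu_i,\nu_0)\le\epsilon$. Each $\nu_i$ lies in infinitely many $O_k$, so it is good. Likewise $(\nu_i,\nu_{i'})\in\mathcal D$ for $i\ne i'$. By Lemma 4.3, $\bar\nu:=M^{-1}\sum\nu_i$ is good.

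We now estimate the correlations. If $x\in C_1$, then (5-3) gives $\|c_{\nu_i}(x)-c_{\nu_0}(x)\|\le\epsilon$ for all $i$.

Let $x\in C_{k+1}\setminus C_k$ and $i\ne i(k)$. Then $\nu_i^k=\nu_i^{k-1}$, so $\|c_{\nu_i^k}(x)\|<\epsilon$ by (5-1). By (5-3), the later steps change this vector by at most $\epsilon$ in total. Hence $\|c_{\nu_i}(x)-c_{\nu_0}(x)\|\le3\epsilon$. For the one remaining index we use the trivial bound $2$. Thus
$$\Big\|M^{-1}\sum_ic_{\nu_i}(x)-c_{\nu_0}(x)\Big\|\le3\epsilon+2/M\qquad\text{for all }x\in\Gamma .$$

The difference $c_{\bar\nu}(f,f';x)-M^{-1}\sum_ic_{\nu_i}(f,f';x)$ equals
$$M^{-1}\sum_i(\nu_i-\nu_0)(f)\,(\nu_i-\nu_0)(f')-(\bar\nu-\nu_0)(f)\,(\bar\nu-\nu_0)(f').$$
So $\|c_{\bar\nu}(x)-M^{-1}\sum_ic_{\nu_i}(x)\|\le2\epsilon^2$. Together with $d(\bar\nu,\nu_0)\le\epsilon$, these estimates prove the lemma. ∎

*Proof of Theorem 5.1.* Each set $O_k\cap\mathrm{Mix}$ is $d^*$-open in $\mathrm{Mix}$. Given $\nu_0\in\mathrm{Mix}$, take $\bar\nu$ from Lemma 5.2. Then $\bar\nu\in O_k$. By Lemma 2.2, for large $j$ the measure $[\Phi_j,\bar\nu]$ lies in $O_k\cap\mathrm{Mix}$, and its $d^*$-distance from $\nu_0$ is less than $7\epsilon+2/M$. Hence $O_k\cap\mathrm{Mix}$ is $d^*$-dense. Since $(\mathrm{Mix},d^*)$ is complete, the Baire theorem applies. ∎

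## 6. Realization of arbitrary sets as spectral multiplicities

*Proof of Theorem 0.1.* Suppose first that $E\ne\{\infty\}$, and keep the notation of Section 4. The set $\mathrm{Mix}$ is non-empty by Lemma 2.1, so Theorem 5.1 provides a good mixing measure $\nu$. Put
$$L:=\{k\in K\mid b(k)=1\text{ for all }b\in B_0\}.$$
Let $X:=\Omega/L$, and let $\mu$ be the image of $\nu$. Since $G$ commutes with $L$, it acts on $(X,\mu)$. Denote this action by $T$. It is mixing, because $G$ is closed in $\Gamma$. For the same reason $H_\nu=L^2_0(\nu)$.

For $0\ne b\in B$, let $\mathcal H_b\subset L^2(\nu)$ be the subspace on which $K$ acts by $b$. Then
$$L^2_0(X,\mu)=H_{\nu,0}\oplus\bigoplus_{0\ne b\in B_0}\mathcal H_b.\tag{6-1}$$
We verify four claims.

*(A) All summands in (6-1) are non-zero, and $T$ is free.* For $b\in B$ and a non-zero $u\in C_c(G)$, put
$$F_{u,b}(\omega):=\int_{G\times K}u(g)b(k)\omega(gk)\,dg\,dk.$$
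This is a non-constant continuous function on which $K$ acts by $b$. Since $\nu$ has full support, the first assertion follows.

Translating $F_{u,0}$ by an element of $G$ translates $u$. By full support again, no $g\ne e$ acts trivially on $L^2(X,\mu)$. Since $G$ is Abelian, the stabilizer of a point of $X$ is a $T$-invariant Borel function of that point. By ergodicity it is constant almost everywhere, and hence trivial.

*(B) $G$ has homogeneous spectrum of multiplicity $n$ in $H_{\nu,0}$.* The multiplicity is at most $n$ by Definition 4.1(a).

The group $Q$ acts on $H_{\nu,0}$ and commutes with $G$. Consider the projection-valued spectral measure of $A^n$ on $\widehat A^{\,n}$. For $i\ne i'$, the set $\{\chi\mid\chi_i=\chi_{i'}\}$ is the annihilator of an infinite subgroup of $A^n$. That subgroup is closed and non-compact in $\Gamma$, so by mixing it has no non-zero invariant vector in $L^2_0(\nu)$. Hence the spectral measure is carried by the characters with pairwise distinct coordinates.

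The group $\mathbb Z/n\mathbb Z$ acts freely on this set of characters. A Borel fundamental domain and its shifts split $H_{\nu,0}$ into $n$ orthogonal $G$-invariant subspaces, which $\mathbb Z/n\mathbb Z$ permutes cyclically. They carry equivalent representations of $G$. So the multiplicity is at least $n$ almost everywhere.

*(C) For $b\in\mathcal B$, the group $G$ has simple spectrum in $\mathcal H_b$. These representations are disjoint from each other and from the one in $H_{\nu,0}$.* Indeed, $\mathcal H_b=\bigoplus_\theta H_{\nu,(b,\theta)}$. So the claim follows from Definition 4.1(a), (b) and (S1).

*(D) The representations of $G$ in $\mathcal H_b$ and $\mathcal H_{qb}$ are equivalent for $q\in Q$.* They are intertwined by $U_\nu(q)$.

By (4-1) and (D), the sum (6-1) contains exactly $\#(Ab\cap B_0)$ copies of $\mathcal H_b$ for each $b\in\mathcal B$. Claims (A)–(C) and Algebraic Lemma 1.1 now give
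$$\mathcal M(T)=\{n\}\cup\{\#(Ab\cap B_0)\mid 0\ne b\in B_0\}=E.$$
This proves (i).

Let $g$ be non-compact. Since $\nu\in\mathcal I$ and $L^2_0(X,\mu)$ is a $G$-invariant subspace of $H_\nu$, we have $W^*(U_T(g))=W^*(U_T)$. By (S2), $\mathcal M(T_g)=E$. This proves (ii).

Finally, let $E=\{\infty\}$. Take the action just constructed for the set $\{1\}$ and form its countable Cartesian power. This action is free and mixing. Its Koopman representation is a direct sum of tensor powers of the original one, each repeated infinitely often. So it has homogeneous spectrum of infinite multiplicity, and so does each of its operators. ∎

**Remark 6.1.** The hypotheses of Theorem 0.1 are necessary. An ergodic action of a compact Abelian group has simple spectrum. If $T$ is mixing and $g$ lies in a compact subgroup of $G$, then $U_T(g)$ has pure point spectrum. Its eigenspaces in $L^2_0$ are $G$-invariant, and hence infinite dimensional by mixing. Thus $\mathcal M(T_g)=\{\infty\}$ for such $g$.

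**Remark 6.2.** The equality $W^*(U_T(g))=W^*(U_T)$ also shows that $\mathcal M(T\restriction G')=E$ for every closed subgroup $G'$ containing a non-compact element. For $G=\mathbb R^d$ or $\mathbb Z^d$, this covers all non-trivial closed subgroups.
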